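\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{hypothesis}{Hypothesis}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tri}{\mathsf{t}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

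\title[Fractional fluid limits of the Boltzmann equation]{Fractional fluid limits of the nonlinear Boltzmann equation for polydisperse hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q20, 35R11, 76P05, 82C40}
\keywords{Boltzmann equation; hard spheres; gas mixtures; heavy tails; anomalous diffusion; fractional Navier--Stokes--Fourier system}

\begin{document}

\begin{abstract}
We derive fractional fluid equations from the nonlinear Boltzmann equation for two gases with elastic binary collisions. The first consists of hard spheres made of one material, whose radii have a density vanishing like $r^b$ at the origin, with $0<b<\frac12$. Equipartition of energy gives this gas a heavy-tailed velocity distribution, and we prove that \emph{Fourier's law fails}: the limit is the incompressible Euler system, together with an advection--diffusion equation of order $\frac{5+2b}{3}$ for the temperature, with an explicit conductivity. For the second gas, which has equal masses and non-additive diameters, we obtain the \emph{full fractional Navier--Stokes--Fourier system}. The convergence is strong, has an algebraic rate, and holds for large well-prepared data as long as the fluid solution is smooth. The earlier fractional limits with conservation of mass, momentum and energy, by Hittmeir and Merino-Aceituno and by Bouin, Kanzler and Mouhot, concern linear model equations. The main difficulties here are that the mass ratios and the Reynolds number are unbounded.
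\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{s:intro}

Kinetic theory explains viscosity and heat conduction by collisions between molecules. When the equilibrium velocity distribution has heavy tails, the laws of Newton and Fourier are expected to become non-local. This has been proved for many linear transport equations in which the heavy tail is part of the model. It seems at odds with Boltzmann's equation itself, whose equilibria are Maxwellian by the $H$-theorem. We show that fractional laws do arise from Boltzmann's equation when the particles are not all of the same size.

We label the species by $s\in(0,1]$ and denote by $n$ their distribution, by $m=m(s)$ their mass and by $\Sigma(s,s_*)$ their total cross-sections. The density of particles is $F_s(t,x,v)\,n(\mathrm ds)$, with $x\in\T^3$ and $v\in\R^3$. It obeys
\begin{equation}\label{eq:boltz}
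\pa_tF_s+v\cdot\nabla_xF_s=Q_s(F),
\end{equation}
where
\[
Q_s(F)=\int_0^1\!\!\int_{\R^3}\!\int_{\mathbb S^2}\Sigma(s,s_*)|v-v_*|\big[F_s(v')F_{s_*}(v_*')-F_s(v)F_{s_*}(v_*)\big]\frac{\mathrm d\sigma}{4\pi}\dd v_*\,n(\mathrm ds_*)
\]
and, with $m_*=m(s_*)$,
\[
v'=\frac{mv+m_*v_*+m_*|v-v_*|\sigma}{m+m_*},\qquad v_*'=\frac{mv+m_*v_*-m|v-v_*|\sigma}{m+m_*}.
\]
The collisions conserve momentum, energy and the number of particles of each species. We use the following notation.
\begin{itemize}
\item The reduced velocity is $w=\sqrt m\,v$, and $M(w)$ is the standard Gaussian density. The reference equilibrium is $M_s(v)=m^{3/2}M(w)$.
\item We set $p=mv=\sqrt m\,w$ and $\psi=\frac{|w|^2-3}{2}$. Note that $v\otimes p=w\otimes w$.
\item The inner product and norm of $L^2(M\dd w)$ are $\la\cdot,\cdot\ra$ and $\|\cdot\|$, and $\la f\ra=\la f,1\ra$. Those of $L^2(n\otimes M\dd w)$ are $\la\cdot,\cdot\ra_n$ and $\|\cdot\|_n$.
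\item For functions depending on $x$, an integer index $l$, as in $\|f\|_{n,l}$, means that the $H^l(\T^3)$ norm is taken first. The index $0$ is omitted.
\end{itemize}

\begin{hypothesis}[Distribution of the species]\label{hyp:n}
The measure $n(\mathrm ds)=\mathfrak n(s)s^{\alpha-1}\dd s$ is a probability, and $\mathfrak n$ is positive and H\"older continuous on $[0,1]$.
\end{hypothesis}

\begin{hypothesis}[Collisions]\label{hyp:gas}
The gas is one of the following two.
\begin{itemize}
\item[(A)] Hard spheres of one material. The radius is $r=s^{2/3}$, the mass is $m=r^3=s^2$, and $\Sigma=\pi(r+r_*)^2$. We assume $\frac23<\alpha<1$ and set $\beta=\frac23$.
\item[(B)] Hard spheres of mass $m=1$ and diameter $s$, with contact distance $\sqrt{ss_*}$, so that $\Sigma=\pi ss_*$. We assume $\frac12<\alpha<1$ and set $\beta=0$.
\end{itemize}
\end{hypothesis}

In gas (A) the radii have a bounded density, which behaves like $r^b$ near $0$ with $b=\frac{3\alpha}2-1\in(0,\frac12)$. Each species is Maxwellian at equilibrium, but the velocity distribution of the whole gas has a heavy tail:
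\[
\int_0^1M_s(v)\,n(\mathrm ds)\sim C|v|^{-3-\alpha}\qquad\text{as }|v|\to\infty .
\]

The gas is fixed, and only the scale of observation varies. For a Knudsen number $\ve\ll1$ we set
\[
\zeta=1+\alpha,\qquad\delta=\ve^{\alpha},\qquad R=\delta/\ve .
\]
Thus $\ve\delta=\ve^\zeta$, the Mach number is $\delta$, and the Reynolds number $R$ tends to infinity. The rescaled equation is
\begin{equation}\label{eq:scaled}
\ve^\zeta\pa_tF_s+\ve\,v\cdot\nabla_xF_s=Q_s(F),\qquad F_s=M_s(1+\delta g_s).
\end{equation}
Its limit will be the system
\begin{equation}\label{eq:fluid}
\begin{cases}
\bar m\,(\pa_tu+u\cdot\nabla u)+\mu(-\Delta)^{\zeta/2}u+\nabla P=0,\qquad\nabla\cdot u=0,\\[2pt]
\frac52(\pa_t\theta+u\cdot\nabla\theta)+\kappa(-\Delta)^{\zeta/2}\theta=0,
\end{cases}
\qquad\bar m=\int m\dd n .
\end{equation}
We measure the variations of the composition of the gas by
\[
Z(g)=R^{1/2}\|s^{1/2}\la g\ra^\flat\|_{n,2},\qquad\text{where}\quad\rho^\flat=\rho-\frac{\int s\rho\dd n}{\int s\dd n}.
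\]

\begin{theorem}[Macroscopic limit]\label{t:main}
Assume Hypotheses \ref{hyp:n} and \ref{hyp:gas}, and define $\mu$ and $\kappa$ as follows.
\begin{itemize}
\item For gas {\rm(A)}, $\mu=0$ and
\begin{equation}\label{eq:kappa}
\kappa=\frac{2\sqrt{2\pi}\;\mathfrak n(0)}{3A_0\cos\frac{\pi\alpha}2}\,(6A_0A_1)^{\frac{1-\alpha}2},\qquad A_0=\pi\int r^2\dd n,\quad A_1=\pi\int\frac{\mathrm dn}{r}.
\end{equation}
\item For gas {\rm(B)}, $\mu>0$ and $\kappa>0$ are given by \eqref{eq:coeffs}.
\end{itemize}
There is $\gamma>0$, depending only on the gas, with the following property. Let $(u,\theta,P)$ be any smooth solution of \eqref{eq:fluid} on $[0,T]\times\T^3$, and put
\[
a_0=u\cdot mv+\theta\,\frac{m|v|^2-5}{2}.
\]
Then there are $\ve_0,\mathfrak e_0,C>0$ such that, if $\ve\le\ve_0$ and $F^{\rm in}_s=M_s(1+\delta g^{\rm in}_s)\ge0$ satisfies
\[
\mathfrak e:=\|g^{\rm in}-a_0(0)\|_{n,3}+Z(g^{\rm in})\le\mathfrak e_0,\qquad\sup_s\|g_s^{\rm in}\|_3\le\delta^{-1/2},
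\]
then \eqref{eq:scaled} has a non-negative solution on $[0,T]$ with this datum, and
\[
\sup_{0\le t\le T}\|g(t)-a_0(t)\|_{n,3}\le C(\mathfrak e+\ve^\gamma).
\]
The solution is unique in the class of Proposition \ref{p:local}.
\end{theorem}

\begin{remark}
No smallness of $u$, $\theta$ or $T$ is required. One may start from the local Maxwellians with density $1-\delta\theta(0)$, velocity $\delta u(0)$ and temperature $1+\delta\theta(0)$, for which $Z=0$ and $\mathfrak e=O(\delta)$. We do not treat ill-prepared data or weak solutions of \eqref{eq:fluid}, and we have not optimised $\gamma$.
\end{remark}

For a gas of identical particles, the incompressible limits of the Boltzmann equation are well understood. They have been obtained by spectral methods \cite{EP,BU,GL}, by asymptotic expansions \cite{DEL} and by entropy methods \cite{BGL,GSR,SR}, and the limit equations are local. For finitely many species, the spectral gap and the perturbative theory are in \cite{BD}, and a diffusive limit is in \cite{BB}. The constants in these works depend on the masses. The Boltzmann equation with a continuum of masses is used in physics to describe polydisperse gases, see for instance \cite{BT}.

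Fractional diffusion was derived from linear kinetic equations with one invariant by Mellet, Mischler and Mouhot \cite{MMM}, Mellet \cite{Mel}, and Jara, Komorowski and Olla \cite{JKO}. Degenerate collision frequencies were treated in \cite{BMP,MM}, and Bouin and Mouhot \cite{BM} gave a unified spectral theory. Matthies and Syntaka \cite{MS} start from a Rayleigh gas. Fractional Navier--Stokes equations are obtained in \cite{Zh} by a Chapman--Enskog expansion of a BGK model with heavy-tailed waiting times.

The closest works are those of Hittmeir and Merino-Aceituno \cite{HM} and of Bouin, Kanzler and Mouhot \cite{BKM}, the latter being our starting point. In \cite{HM} the authors ask for a kinetic derivation of fractional fluid dynamics, and treat a linear BGK operator as a first step. The article \cite{BKM} covers an abstract class of linear operators with heavy-tailed equilibrium, under assumptions on their fluid modes. When energy is conserved, both obtain a linear fractional heat equation and a frozen momentum. Gas (A) is a mechanical and nonlinear counterpart of that picture. Gas (B) shows that viscosity and heat conduction can also be fractional on the same time scale, which does not happen in \cite{HM,BKM}. Neither gas falls under the assumptions of these papers. We know of no earlier derivation of fractional fluid equations from the nonlinear Boltzmann equation for an elastic gas.

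Several of our ingredients have a history. That superposed Maxwellians can produce a power law is familiar in statistical physics \cite{BC}. The expansion of the collision operator for a light particle goes back to Lorentz and Davydov, see \cite{CC,DL}. Our cell problem is related to the auxiliary equation of \cite{Mel}, and the mechanism at work in gas (B) to that of \cite{BMP}. Lemma \ref{l:tri} uses a change of variables in the spirit of the cancellation lemma of \cite{ADVW}, and Lemma \ref{l:pair} a reduction to Maxwell molecules, as in \cite{BaM}. The comparison with an approximate solution follows \cite{Caf,DEL}, and our modified energy imitates the relative entropy of \cite{Yau,SR}.

Section \ref{s:strategy} explains the mechanism and states three intermediate results. They are proved in Section \ref{s:collision} (the collision operator), Section \ref{s:approx} (the approximate solution) and Section \ref{s:local} (local solutions). Theorem \ref{t:main} is deduced in Section \ref{s:convergence}.

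\section{Strategy of the proof of Theorem \ref{t:main}}\label{s:strategy}

We first describe the mechanism informally. In both gases, a particle of species $s$ takes a time $1/s$ to exchange its energy with the rest of the gas, and covers a distance $1/s$ meanwhile. In gas (B) it flies freely. In gas (A) it makes $s^{-2}$ steps of length one at speed $1/s$, bouncing off heavier spheres with almost no loss of energy. The classical conductivity would be of order $\int s^{-1}\dd n$, which is infinite. Over distances $1/\ve$, heat is carried by the species $s\approx\ve$. They form a fraction $\ve^\alpha$ of the gas and relax at rate $\ve$, which gives the time scale $\ve^{-1-\alpha}$. In gas (B) they carry momentum as well.

We now set up the equation for $g$. For a pair of species let
\[
c=\sqrt{\frac{m_*}{m+m_*}},\qquad c_*=\sqrt{\frac{m}{m+m_*}},\qquad\vt=cc_*,\qquad k=\Sigma\sqrt{\frac1m+\frac1{m_*}} .
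\]
Let $\E$ denote the expectation over independent standard Gaussian vectors $w,w_*$ and a uniform $\sigma\in\mathbb S^2$. In reduced variables the collision reads
\[
z=cw-c_*w_*,\quad y=c_*w+cw_*,\qquad w'=c_*y+c|z|\sigma,\quad w_*'=cy-c_*|z|\sigma,
\]
and $\Sigma|v-v_*|=k|z|$. Exchanging $(w,w_*)$ and $(w',w_*')$ preserves $\E$ and $|z|$. Writing $f'=f(w')$, we define
\[
\tri(h,g,f)=\E\big[|z|\,h(w_*)g(w)(f'-f)\big],\qquad\la\Gamma_s(h,g),f\ra=\int k\,\tri(h_{s_*},g_s,f)\,n(\mathrm ds_*),
\]
and
\[
B(h,g)=\Gamma(h,g)+\Gamma(g,h),\qquad Lg=-B(1,g),\qquad\cL_sg=-\Gamma_s(1,g).
\]
Equation \eqref{eq:scaled} becomes
\begin{equation}\label{eq:g}
\cT g+\frac1{\ve\delta}Lg=\frac1\ve\Gamma(g,g),\qquad\cT=\pa_t+\frac1\delta v\cdot\nabla_x .
\end{equation}

Let $\cI$ be the span of $p_1,p_2,p_3,\psi$, with coefficients independent of $s$, and let $|\chi|$ be the norm of the coefficients of $\chi\in\cI$. The \emph{invariants} are the functions $\ell=\rho_s+\chi$ with $\chi\in\cI$ and $\rho_s$ independent of $w$. We write $|\ell_s|=|\rho_s|+|\chi|$. Every $B(h,g)$ is \emph{conservative}, that is, orthogonal to the invariants. Since $\ell(w)+\ell(w_*)$ is preserved by collisions, we also have
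\begin{equation}\label{eq:quad}
L\ell=0,\qquad B(\ell,\tilde\ell)=L(\ell\tilde\ell).
\end{equation}

The dissipation is measured by
\begin{gather*}
d(f)=\tfrac12\E\big[|z|(f'-f)^2\big],\qquad D_s(f)=\la\cL_sf,f\ra=\int k\,d(f)\,n(\mathrm ds_*),\\
D(f)=\la Lf,f\ra_n=\frac14\iint k\,\E\Big[|z|\big(f_s(w')+f_{s_*}(w_*')-f_s(w)-f_{s_*}(w_*)\big)^2\Big]n(\mathrm ds)n(\mathrm ds_*).
\end{gather*}
We use the norms
\begin{gather*}
N_s(f)^2=D_s(f)+s\|f\|^2,\qquad N_s^*(C)=\sup_{D_s(f)\le1}\la C,f\ra,\\
N(f)^2=\int N_s(f_s)^2\dd n,\qquad N^*(C)^2=\int N_s^*(C_s)^2\dd n,\qquad\|f\|_\sharp^2=\sup_{0<\lambda\le1}\lambda^{-\alpha}\|\one_{s\le\lambda}f\|_n^2,
\end{gather*}
and the average
\[
\cK h(s)^2=\int\max(s,s_*)^{-\beta}N_{s_*}(h_{s_*})^2\,n(\mathrm ds_*).
\]
The space $\cV_s$ consists of the $f\in L^2((1+|w|)M)$ with $N_s(f)<\infty$. The space $\cV$ consists of the families $f_s\in\cV_s$ with $\|f\|_n+N(f)<\infty$.

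Because $\int s^{-1}\dd n=\infty$, the dissipation does not control the orthogonal projection on $\cI$. We therefore let $\chi^f$ be the orthogonal projection of $f$ on $\cI$ in $L^2(\one_{s>\ve}n\otimes M)$, and we set
\[
\rho^f_s=\la f_s\ra,\qquad\ell^f=\rho^f+\chi^f,\qquad f^\perp=f-\ell^f .
\]
Clearly $|\chi^f|\lesssim\|f\|_n\le\|f\|_\sharp$. Finally, we fix a smooth $\varphi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and put $\Lambda=|\log\ve|$ and $\varphi_\ve=\varphi(|w|/\Lambda)$. Implicit constants never depend on $s$, $s_*$ or $\ve$. The exponent $\gamma>0$ depends only on the gas and may decrease from line to line.

The first result controls the collision operator uniformly in the mass ratio.

\begin{proposition}[Estimates on the collision operator]\label{p:collision}
Let $\Phi$ be a fixed polynomial in $(p,\psi)$, let $\chi\in\cI$, and let $\ell$ be an invariant.
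\begin{itemize}
\item[(i)] For each species,
\begin{gather}
N_s(f-\la f\ra)^2\lesssim D_s(f),\qquad|\la vg,f\ra|\lesssim s^{-1}N_s(g)N_s(f),\label{eq:gap}\\
N_s(\Phi)\lesssim s^{1/2},\qquad N_s((1-\varphi_\ve)\Phi)\lesssim\ve,\qquad N_s(\varphi_\ve\chi f)\lesssim\Lambda^2|\chi|N_s(f).\label{eq:mult}
\end{gather}
\item[(ii)] For each species,
\begin{equation}\label{eq:bils}
\begin{gathered}
N_s^*(\Gamma_s(h,g))\lesssim\|h\|_\sharp N_s(g)+\|g_s\|\,\cK h(s),\\
N_s^*(\Gamma_s(\ell,g))\lesssim\|\ell\|_\sharp N_s(g),\qquad N_s^*(\Gamma_s(h,\ell))\lesssim|\ell_s|\,\cK h(s).
\end{gathered}
\end{equation}
For functions of $x$, these bounds hold with an index $l\ge2$ on every norm. They also hold with index $0$ on the left and on one factor, and index $2$ on the other factor.
\item[(iii)] Every $f\in\cV$ can be written $f=\rho^f+\chi^\circ+f^\circ$, with $\chi^\circ\in\cI$ and $N(f^\circ)^2\lesssim D(f)$.
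\end{itemize}
\end{proposition}

We record some consequences. Since $\beta<\alpha$, a dyadic sum gives
\begin{equation}\label{eq:K}
\lambda^{-\alpha}\int_{s\le\lambda}\|g_s\|^2\,\cK h(s)^2\dd n\lesssim\|g\|_\sharp^2\int\max(\lambda,s)^{-\beta}N_s(h)^2\dd n .
\end{equation}
Taking $\lambda=1$, and using \eqref{eq:bils} and then \eqref{eq:quad}, we get
\begin{gather}
N^*(B(h,g))\lesssim\|h\|_\sharp N(g)+\|g\|_\sharp N(h),\qquad N^*(B(\ell,g))\lesssim\|\ell\|_\sharp N(g),\label{eq:bil}\\
N^*\big(B(h,g)-L(\ell^h\ell^g)\big)\lesssim\|h\|_\sharp N(g^\perp)+\|g\|_\sharp N(h^\perp).\label{eq:bilperp}
\end{gather}
Next, set
\[
[U]^2=\|U\|_n^2+\frac1{\ve\delta}D(U),
\]
and decompose $U$ as in (iii). Since $\int_{s>\ve}s^{-1}\dd n\lesssim R$, the Cauchy--Schwarz inequality gives $|\chi^U-\chi^\circ|\lesssim R^{1/2}N(U^\circ)$. Hence, for every conservative $C$,
\begin{equation}\label{eq:test}
\begin{gathered}
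N(U^\circ)\lesssim(\ve\delta)^{1/2}[U],\qquad N(U^\perp)\lesssim R^{1/2}D(U)^{1/2}\le\delta[U],\qquad|\chi^\circ|\lesssim[U],\\
\ve^{-1}|\la C,U\ra_n|\lesssim R^{1/2}N^*(C)[U].
\end{gathered}
\end{equation}
Finally, $\la v\Phi\ra$ is bounded uniformly in $s$. Indeed the monomials without a factor $p$ contribute nothing by parity, and $v\otimes p=w\otimes w$. The same is true after multiplication by $\varphi_\ve$. With \eqref{eq:gap} and \eqref{eq:mult} this gives
\begin{equation}\label{eq:flux}
|\la v\Phi,f_s\ra|\lesssim|\ell_s^f|+\ve^{-1/2}N_s(f^\perp)\qquad\text{for }s>\ve .
\end{equation}
We will often use that $(R\delta)^{1/2}=\delta\ve^{-1/2}=\ve^{\alpha-1/2}$ is a positive power of $\ve$.

The fractional operators appear in the second result. The usual Hilbert expansion breaks down for $s\lesssim\ve$, and we replace it there by the solution of a cell problem.

\begin{proposition}[Construction of the approximate solution]\label{p:approx}
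For $(u,\theta,P)$ as in Theorem \ref{t:main}, there is a function $a$ such that, for every $l$ and uniformly on $[0,T]$,
\begin{equation}\label{eq:a}
\begin{gathered}
\|a\|_{\sharp,l}\lesssim1,\qquad\|a-a_0\|_{n,l}+\|\pa_t(a-a_0)\|_{n,l}\lesssim\delta^{1/4},\\
N(a-a_0)_l\lesssim\delta^{1/2},\qquad N(a^\perp)_l\lesssim\delta .
\end{gathered}
\end{equation}
Its residual $S=\frac1\ve\Gamma(a,a)-\cT a-\frac1{\ve\delta}La$ satisfies, for every multi-index $j$ and every $U\in L^2_x\cV$,
\begin{equation}\label{eq:S}
|\la\pa_x^jS,U\ra_n|\lesssim\ve^\gamma[U],\qquad\|s^{1/2}\la S\ra\|_{n,2}\lesssim\delta^{1/2}.
\end{equation}
\end{proposition}

In gas (A) every sphere is hit infinitely often by much lighter ones, so that \eqref{eq:g} resembles a Boltzmann equation without cutoff. For an interval $I$ of length at most $\ve\delta$, let
\[
\|g\|_I^2=\sup_{0<\lambda\le1}E_\lambda(g),\qquad E_\lambda(g)=\lambda^{-\alpha}\Big[\sup_{I}\|\one_{s\le\lambda}g\|_{n,3}^2+\frac1{\ve\delta}\int_IN(\one_{s\le\lambda}g)_3^2\dd t\Big].
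\]
A \emph{solution} is a function $g$, with $\|g\|_I$ finite on such intervals, that satisfies \eqref{eq:g} in $L^2_tH^2_x\cV_s'$ for almost every $s$.

\begin{proposition}[Local solutions]\label{p:local}
There are $\eta,C_0>0$, independent of $\ve$, with the following property. If $\delta\|g^{\rm in}\|_{\sharp,3}\le\eta$, then \eqref{eq:g} has a unique solution on $I=[0,\ve\delta]$ with datum $g^{\rm in}$ and $\delta\|g\|_I\le C_0\eta$. It is continuous in time for $\|\cdot\|_{n,3}$ and satisfies $\|g\|_I\le C_0\|g^{\rm in}\|_{\sharp,3}$. If $1+\delta g^{\rm in}\ge0$, then $1+\delta g\ge0$.
\end{proposition}

It remains to compare $g$ with $a$. By \eqref{eq:test}, a plain energy estimate would allow growth at the rate $R\to\infty$. In Section \ref{s:convergence} we remove this growth by testing the equation against an approximation of the derivatives of $\log F$, and by a separate estimate on the composition.

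\section{Estimates on the collision operator (Proof of Proposition \ref{p:collision})}\label{s:collision}

\subsection{A norm adapted to a pair of species}

We fix a pair of species. Unless stated otherwise, constants do not depend on $(c,c_*)$. Let
\[
\nu=c|w|+c_*,\qquad\omega=1+|w|+\frac1\nu,\qquad\|f\|_\nu=\|\nu^{1/2}f\|,\qquad\nn f^2=\|f\|_\nu^2+\|\nabla f\|_\nu^2 .
\]
We have $\E[|z|\,|\,w]\approx\nu$, and
\begin{equation}\label{eq:hardy}
\|f\|\le\|\omega f\|_\nu\lesssim\nn f,\qquad\|f-\la f\ra\|_\nu\lesssim\|\nabla f\|_\nu .
\end{equation}
For the bound on $\|\omega f\|_\nu$, integrate $f^2$ against $\nabla\cdot(\nu wM)$. When $c>c_*$, integrate it also against $\nabla\cdot(\hat wM)=(2/|w|-|w|)M$, where $\hat w=w/|w|$. When $c\le c_*$, the weight $1/\nu$ is bounded. For $\nu=|w|$, this bound shows that $H^1(|w|M)$ embeds compactly in $L^2((1+|w|)M)$, which yields the last inequality of \eqref{eq:hardy} for that weight. Adding the Gaussian Poincar\'e inequality gives it for every $\nu$.

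We call $f_1$ \emph{regular} if $\nn{f_1}<\infty$ and if, in the case $c>c_*$, it is also radial. Define the Hilbert norm
\[
K(f)^2=\inf\big\{\|f_0\|_\nu^2+\vt^2\nn{f_1}^2:\ f=f_0+f_1,\ f_1\text{ regular}\big\}.
\]
By \eqref{eq:hardy} and $\vt\le\nu$,
\begin{equation}\label{eq:Kbasic}
\vt\|f\|+\vt\|f\|_\nu\lesssim K(f)\le\|f\|_\nu .
\end{equation}
Replacing $f_1$ by $\varphi(\vt|w|)f_1$ costs only a constant factor, again by \eqref{eq:hardy}. So we may always take $f_1$ supported in $\{|w|\le1/\vt\}$.

\subsection{The trilinear estimate}

\begin{lemma}\label{l:tri}
Let $J(h)=\la|w|w\,h\ra$. Then
\[
|\tri(h,g,f)|\lesssim\big(\|h\|K(g)+c_*|J(h)|\,\|g\|\big)K(f).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a crude bound.} By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
|\tri(h,g,f)|\le\|h\|\,\|g\|_\nu\,\tilde d(f)^{1/2},\qquad\tilde d(f)=\E\Big[\frac{|z|^2}{\nu(w)}(f'-f)^2\Big].
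\end{equation}
We claim that $\tilde d(f)\lesssim\|f\|_\nu^2$. After exchanging primed and unprimed variables, it suffices to show that $\E[|z|^2/\nu(w')\,|\,w]\lesssim\nu(w)$. By Newton's theorem, the mean of $1/|\cdot|$ over any sphere of radius $\varrho$ is at most $1/\varrho$. So the mean of $1/\nu(w')$ over $\sigma$ is at most $1/(c^2|z|)$, which settles the case $c\ge\frac12$. If $c<\frac12$, then $|z|\le c|w'|+2c^2|z|+|w_*|$. Hence $|z|\lesssim\nu(w')(1+|w_*|)$, and the claim follows again.

By \eqref{eq:Kbasic}, this proves the lemma when $\vt$ is bounded below. From now on $\vt$ is small. The particle $w$ is then either \emph{heavy} ($c$ small) or \emph{light} ($c_*$ small).

\emph{Step 2: a collision is close to a translation.} Write $|z|\sigma=Oz$ with $O$ uniform in $SO(3)$. Then
\begin{align*}
w'&=w+X,&X&=c(O-I)z&&\text{in the heavy case},\\
w'&=O(w+X),&X&=c_*(O^{-1}-I)y&&\text{in the light case}.
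\end{align*}
Fix $w_*$ and $O$. The field $X$ is affine in $w$, with $|X|\lesssim\vt|w_*|+\vt^2|w|$ and $|\nabla X|\lesssim\vt^2$. Put $w_\tau=w+\tau X$ for $0\le\tau\le1$. In both cases $f_1(w')=f_1(w_1)$ if $f_1$ is regular.

Let $\Upsilon$ stand for any factor of the form $C\exp(C|w_*|+C\vt^2|w_*|^2)$. For small $\vt$ we have $\E[|h(w_*)|\Upsilon]\lesssim\|h\|$, so these factors are harmless. Suppose that one of the points $w_\tau$ lies in $\{|w|\le1/\vt\}$. Then $|X|\lesssim\vt(1+|w_*|)$, and both $\nu$ and $M$ vary by at most a factor $\Upsilon$ along the segment. Moreover $|z|\le\Upsilon\nu$, and the Jacobian of $w\mapsto w_\tau$ is close to $1$.

For a Lipschitz function $\Psi$ supported in $\{|w|\le1/\vt\}$,
\[
\frac{\mathrm d}{\mathrm d\tau}\int\Psi(w)H(w_\tau)\dd w=-\int\nabla\cdot\big(\Psi\,(I+\tau\nabla X)^{-1}X\big)H(w_\tau)\dd w .
\]
Let $g_1$ be regular and supported in that ball. We apply this identity to $\Psi=|z|Mg_1$ and to $\Psi X$, arguing by density. Since $|\nabla\Psi|\le\Upsilon\nu M(|\nabla g_1|+\omega|g_1|)$, the bound \eqref{eq:hardy} gives
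\begin{equation}\label{eq:transl}
\Big|\int\Psi\,\big(H(w_\tau)-H(w)\big)\dd w\Big|+\frac1\vt\Big|\int\Psi X\big(H(w_\tau)-H(w)\big)\dd w\Big|\le\Upsilon\vt\nn{g_1}\|H\|_\nu .
\end{equation}

\emph{Step 3: the three interactions.} Decompose $g=g_0+g_1$ and $f=f_0+f_1$ almost optimally, with $g_1$ and $f_1$ supported in $\{|w|\le1/\vt\}$.

From $|f_1'-f_1|^2\le|X|^2\int_0^1|\nabla f_1(w_\tau)|^2\dd\tau$ we get $\tilde d(f_1)\lesssim\vt^2\nn{f_1}^2$. Thus $\tilde d(f)\lesssim K(f)^2$, and \eqref{eq:CS} gives the required bound for $\tri(h,g_0,f)$.

For $\tri(h,g_1,f_0)$ in the heavy case, we use \eqref{eq:transl} with $H=f_0$. In the light case we take $H=f_0\circ O$, which leaves the term $\int\Psi\,(f_0\circ O-f_0)\dd w$. As $g_1$ is radial, this term would vanish if $|z|$ were replaced by $|w|$. On the support of $g_1$ we have $\big||z|-|w|\big|\le\Upsilon\vt\le\Upsilon\vt\nu\omega$. So the term is at most $\Upsilon\vt\nn{g_1}\|f_0\|_\nu$.

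For $\tri(h,g_1,f_1)$, write $f_1'-f_1=\int_0^1X\cdot\nabla f_1(w_\tau)\dd\tau$. By \eqref{eq:transl}, we may replace $w_\tau$ by $w$ with an error $\Upsilon\vt^2\nn{g_1}\nn{f_1}$. We then average over $O$. The mean of $X$ is $\vt w_*-c^2w$ in the heavy case and $-\vt w_*-c_*^2w$ in the light case. Up to an error $\Upsilon\vt^2\nu\omega$, the mean of $|z|X$ is therefore $\vt|w_*|w_*$, respectively $-\vt|w|w_*$. This error contributes again $\Upsilon\vt^2\nn{g_1}\nn{f_1}$. In the light case the main term vanishes, because $|w|g_1\nabla f_1$ is odd. In the heavy case it equals $\vt J(h)\cdot\la g_1\nabla f_1\ra$. There $\nu\ge c_*\gtrsim1$, so that $\|g_1\|\lesssim\|g\|+K(g)$ and $\vt\|\nabla f_1\|\lesssim K(f)$. Since $|J(h)|\lesssim\|h\|$, the proof is complete.
\end{proof}

\subsection{Coercivity for a pair of species}

\begin{lemma}\label{l:coer}
If $\|f\|_\nu<\infty$, then $d(f)\approx K(f-\la f\ra)^2$. Consequently $K(f)^2\approx d(f)+\vt^2\|f\|^2$.
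\end{lemma}

\begin{proof}
Since $d(f)=-\tri(1,f,f)$ and $J(1)=0$, the upper bound on $d$ follows from Lemma \ref{l:tri}. In view of \eqref{eq:Kbasic} and $K(1)\lesssim\vt$, it remains to prove that $\inf_{C\in\R}K(f-C)^2\lesssim d(f)$.

\emph{Step 1: large velocities.} We have $d(f)=\E[|z|f^2]-\E[|z|ff']$. By Young's inequality, symmetry and the conservation of energy,
\[
\E\big[|z||ff'|\big]\le\E\big[|z|f^2e^{(|w'|^2-|w|^2)/4}\big]=\E\big[|z|f^2e^{|w_*|^2/4}e^{-|w_*'|^2/4}\big].
\]
By Newton's theorem, the mean of $e^{-|w_*'|^2/4}$ over $\sigma$ is $\lesssim\min(1,1/(c_*|z|))$. So the right-hand side is $\lesssim\la\min(\nu,1/c_*)f^2\ra$. Now $\nu\ge A/c_*$ for $|w|\ge A/\vt$. For a large absolute constant $A$ we obtain
\begin{equation}\label{eq:lyap}
\|f\|_\nu^2\lesssim d(f)+\|\one_{|w|\le A/\vt}f\|_\nu^2 .
\end{equation}

\emph{Step 2: the jump kernel.} Write $|z|\sigma=z-2(z\cdot e)e$ with $e\in\mathbb S^2$ and $z\cdot e<0$. Then $|z|\frac{\mathrm d\sigma}{4\pi}=\frac1\pi|z\cdot e|\dd e$ and $\xi:=w'-w=2c|z\cdot e|e$. Given $w$ and $e$, the variable $z\cdot e$ is Gaussian with mean $c\,w\cdot e$ and variance $c_*^2$. Hence $d(f)=\frac12\iint M(w)\,\mathsf q(w,w')(f'-f)^2\dd w\dd w'$, where
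\[
\mathsf q=\frac{e^{-Y^2/8\vt^2}}{4\pi\sqrt{2\pi}\,c^2c_*|\xi|},\qquad Y=|\xi|+2c^2w\cdot\hat\xi=c_*^2|\xi|+c^2\frac{|w'|^2-|w|^2}{|\xi|}.
\]
If $\vt$ is bounded below, so is $\mathsf q$ for $|w|,|w'|\le A/\vt$. We then conclude by applying \eqref{eq:lyap} to $f$ minus its mean over that ball.

\emph{Step 3: small $\vt$.} Let $\operatorname{dist}(w,w')$ be $|w-w'|$ in the heavy case and $\big||w|-|w'|\big|$ in the light case. Let $\mathsf S(w)=\{w':\operatorname{dist}(w,w')\le\vt\}$. Its volume is $\approx\vt^3$, respectively $\approx\vt\nu^2$. For $|w|\le3A/\vt$ and $\operatorname{dist}(w,w')\le2\vt$, the values of $\nu$, $M$ and $|\mathsf S|$ at $w$ and $w'$ are comparable.

In this region, the two formulas for $Y$ give $|Y|\lesssim\vt$ and $\mathsf q\gtrsim\nu/|\mathsf S(w)|$. In the light case this requires $\hat w\cdot\hat w'\le\frac12$, which ensures $|\xi|\ge\frac12(|w|+|w'|)$. To remove that restriction, we compare $f(w)$ and $f(w')$ through a point $w''\in\mathsf S(w)$ with $\hat w''\cdot\hat w\le\frac12$ and $\hat w''\cdot\hat w'\le\frac12$. Such points fill at least half of $\mathsf S(w)$, and we average over them. In both cases,
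\[
\int_{|w|\le2A/\vt}\operatorname{osc}(w)\,\nu M\dd w\lesssim d(f),\qquad\operatorname{osc}(w)=\frac1{|\mathsf S(w)|}\int_{\mathsf S(w)}(f(w')-f(w))^2\dd w' .
\]
Let $\tilde f(w)$ be the average of $f$ with the weight $\varphi(\operatorname{dist}(w,\cdot)/\vt)$. Then $|f-\tilde f|^2+\vt^2|\nabla\tilde f|^2\lesssim\operatorname{osc}$. The function $f_1=\varphi(\vt|w|/2A)\tilde f$ is regular, and
\[
\|\one_{|w|\le A/\vt}(f-f_1)\|_\nu^2+\vt^2\|\nabla f_1\|_\nu^2\lesssim d(f)+\vt^4\|f\|_\nu^2 .
\]
By the upper bound and \eqref{eq:hardy}, $d(f_1)\lesssim K(f_1-\la f_1\ra)^2\lesssim\vt^2\|\nabla f_1\|_\nu^2$. Applying \eqref{eq:lyap} to $f-f_1$, we obtain
\[
\inf_CK(f-C)^2\lesssim d(f)+\vt^4\|f\|_\nu^2\lesssim d(f)+\vt^2K(f)^2 .
\]
We apply this to $f$ minus the optimal constant and absorb the last term.
\end{proof}

\begin{lemma}\label{l:pair}
Let $\vt\ge\vt_1>0$, and write $H=f(w)+h(w_*)$ and $H'=f(w')+h(w_*')$. If $H$ is orthogonal in $L^2(M\otimes M)$ to $1$, $y$ and $|w|^2+|w_*|^2$, then $\E[H^2]\le C(\vt_1)\,\E[|z|(H'-H)^2]$.
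\end{lemma}

\begin{proof}
We may assume $\la f\ra=\la h\ra=0$, so that $\E[H^2]=\|f\|^2+\|h\|^2$. Let $\Pi$ be the average over the direction of $z$ at fixed $(y,|z|)$. It is an orthogonal projection, and it preserves the degree of Hermite polynomials. We first show, degree by degree, that $\E[H^2]\lesssim\E[(H-\Pi H)^2]$.

Write $|z|\sigma=Oz$, now with $-O$ uniform in $SO(3)$. Given $O$, the standard Gaussian vectors $w'$ and $w$ have covariance $c_*^2I+c^2O$. If $f$ has Hermite degree $j$, it follows that
\[
\E[(\Pi f)^2]=\E[ff']\le\E\big[\|c_*^2I+c^2O\|^j\big]\|f\|^2 .
\]
Almost surely $1$ is not an eigenvalue of $O$, and $|c_*^2+c^2e^{i\phi}|^2=1-2\vt^2(1-\cos\phi)$. So the last expectation tends to $0$ as $j\to\infty$, uniformly in $\vt\ge\vt_1$. The same holds for $h$, which settles the large degrees.

For the finitely many remaining degrees, by compactness in $c$, it suffices to solve $\Pi H=H$ for polynomials. If $H$ is radial in $z$, its $z$-gradient vanishes at $z=0$, that is, $c\nabla f(c_*y)=c_*\nabla h(cy)$. Differentiating gives $\nabla^2f(c_*y)=\nabla^2h(cy)$. The $z$-Hessian of $H$ at $z=0$ is therefore $\nabla^2f(c_*y)$, and it must be a multiple of $I$ for every $y$. Hence $f$ is a combination of $1$, $w$ and $|w|^2$, and $H$ is a combination of $1$, $y$ and $|w|^2+|w_*|^2$. So $H=0$.

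Finally, for every $\eta>0$,
\[
\E[|z|(H'-H)^2]=2\E[|z|(H-\Pi H)^2]\ge2\eta\big(\E[(H-\Pi H)^2]-\E[\one_{|z|\le\eta}H^2]\big).
\]
Given $w$ or $w_*$, the probability that $|z|\le\eta$ is $\lesssim(\eta/\vt)^3$. The last term is thus absorbed when $\eta$ is small.
\end{proof}

\subsection{Summation over the species}

We have $k\vt^2\approx\min(s,s_*)\max(s,s_*)^{-2/3}$ for gas (A), and $k\vt^2\approx ss_*$ for gas (B). Since $\beta<\alpha$,
\begin{equation}\label{eq:kernel}
\int k\vt^2\,n(\mathrm ds_*)\approx s,\qquad k\vt^2\lesssim s_*\max(s,s_*)^{-\beta}.
\end{equation}
Lemma \ref{l:coer} now gives the first bound in \eqref{eq:gap}, and also
\begin{equation}\label{eq:NK}
N_s(f)^2\approx\int kK(f)^2\,n(\mathrm ds_*).
\end{equation}

\emph{Proof of} (i). For gas (B), $N_s(f)^2\approx s\|(1+|w|)^{1/2}f\|^2$, and the second bound in \eqref{eq:gap} is clear. For gas (A), keep only $s_*\ge\frac12$ in \eqref{eq:NK}. There $k\approx1/s$, $\vt\approx s$ and $c\approx1$, and regular functions are radial unless $s\ge\frac12$. Denoting by $f^{\rm rad}$ the spherical mean of $f$, we find
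\begin{equation}\label{eq:aniso}
s\,\||w|^{1/2}f\|^2+s^{-1}\||w|^{1/2}(f-f^{\rm rad})\|^2\lesssim N_s(f)^2 .
\end{equation}
As $v=w/s$ and $\la wg^{\rm rad},f^{\rm rad}\ra=0$, this completes \eqref{eq:gap}.

For \eqref{eq:mult}, we may treat each monomial in $(p,\psi)$ separately. If $c\le c_*$, or if the monomial has no factor $p$, then it is regular, and we use $K\le\vt\nn\cdot$. Otherwise $|p|\le2\vt|w|$, and we use $K\le\|\cdot\|_\nu$. This gives $K(\Phi)\lesssim\vt$ and, by Gaussian decay, $K((1-\varphi_\ve)\Phi)\lesssim\ve\vt$. The same alternative gives $K(\varphi_\ve\chi f)\lesssim\Lambda^2|\chi|K(f)$. In the first case the multiplier preserves regularity and has $W^{1,\infty}$ norm $\lesssim\Lambda^2|\chi|$. In the second case we use \eqref{eq:Kbasic}. We conclude by \eqref{eq:kernel} and \eqref{eq:NK}.

\emph{Proof of} (ii). By Lemmas \ref{l:tri} and \ref{l:coer} and the Cauchy--Schwarz inequality,
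\begin{equation}\label{eq:sum}
\int k|\tri(h_{s_*},g,f)|\,n(\mathrm ds_*)\lesssim\Big(\int k\big[\|h_{s_*}\|^2K(g)^2+c_*^2|J(h_{s_*})|^2\|g\|^2\big]n(\mathrm ds_*)\Big)^{1/2}D_s(f)^{1/2}.
\end{equation}
When $s_*$ ranges over an interval $(\lambda/2,\lambda]$, the quantities $k$, $c$ and $c_*$ vary by bounded factors. So does $K(g)$, because $\vt\approx1$ whenever the notion of regularity changes. This interval has measure $\approx\lambda^\alpha$. The first term in the bracket therefore contributes $\lesssim\|h\|_\sharp^2N_s(g)^2$. If $g=\ell$, then $K(g)\lesssim\vt|\ell_s|$, and by \eqref{eq:kernel} it contributes $\lesssim|\ell_s|^2\cK h(s)^2$.

For the second term we have $kc_*^2|J(h_{s_*})|^2\lesssim N_{s_*}(h)^2$. This is clear for gas (B). For gas (A) it follows from \eqref{eq:aniso} and $kc_*=\Sigma/s_*$. So this term contributes $\lesssim\|g\|^2\cK h(s)^2$. If $h=\rho+\chi$ is an invariant, then $c_*|J(h_{s_*})|\lesssim c_*\sqrt{m_*}|\chi|\lesssim\vt|\chi|$, and it contributes $\lesssim|\chi|^2N_s(g)^2$.

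This proves \eqref{eq:bils}. For functions of $x$, we apply the Sobolev product laws for Hilbert-valued functions to Lemma \ref{l:tri} before summing over $s_*$.

\emph{Proof of} (iii). Let $s_1$ be a small constant, and let $\chi_s\in\cI$ be the orthogonal projection of $f_s$ in $L^2(M)$. For $s,s_*>s_1$, Lemma \ref{l:pair} bounds $\|f_s-\rho_s^f-\chi_s\|^2+|\chi_s-\chi_{s_*}|^2$ by $C(s_1)$ times the integrand of $D(f)$. Let $\chi^\circ$ be the mean of $\chi_s$ over $s>s_1$. Then $\|\one_{s>s_1}f^\circ\|_n^2\le C(s_1)D(f)$. On the other hand, by \eqref{eq:gap},
\[
N(f^\circ)^2\lesssim\int D_s(f^\circ)\dd n=D(f)+\iint k\,\tri(f^\circ_{s_*},1,f^\circ_s)\,n(\mathrm ds)n(\mathrm ds_*).
\]
The last integrand is symmetric in $(s,s_*)$. By \eqref{eq:sum} and \eqref{eq:K}, the region $\min(s,s_*)\le s_1$ contributes $\lesssim s_1^{(\alpha-\beta)/2}N(f^\circ)^2$, which is absorbed for small $s_1$. By Lemma \ref{l:tri}, the rest is at most $C(s_1)\|\one_{s>s_1}f^\circ\|_nN(f^\circ)$. This proves (iii). \qed

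\section{Construction of the approximate solution (Proof of Proposition \ref{p:approx})}\label{s:approx}

Write $a_0=\chi_0-\theta$ with $\chi_0=u\cdot p+\theta\psi$, and put
\[
s_0=\ve^{1/2},\qquad\varpi_s=s^{1/2}\min(1,\ve/s),\qquad\text{so that}\quad\int\varpi_s^2\dd n\lesssim\ve\delta .
\]
All bounds in this section hold uniformly in $(t,x)$, and equally for all derivatives in $(t,x)$.

\subsection{The cell problem}

\begin{lemma}\label{l:cell}
For $s\le s_0$ there are functions $\phi_s(t,x,w)$ and $P_s(t,x)$ such that
\[
\|\phi_s\|+|P_s|\lesssim1,\qquad D_s(\phi_s-\chi_0)^{1/2}\lesssim\varpi_s,\qquad N_s^*(e_s)\lesssim\ve^\gamma\varpi_s,
\]
where $e_s=\ve v\cdot\nabla_x\phi_s+\cL_s(\phi_s-\chi_0)$. Moreover $\la v\cdot\nabla_x\phi_s\ra=0$, and
\[
\la v\cdot\nabla_x\phi_s,\psi\ra=|\nabla|\,\kappa_0\Big(\frac s{\ve|\nabla|}\Big)\theta,\qquad\la v\cdot\nabla_x\phi_s,p\ra=|\nabla|\,\mu_0\Big(\frac s{\ve|\nabla|}\Big)u+\nabla P_s .
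\]
The functions $\kappa_0$ and $\mu_0$ depend only on the gas, and $0\le\kappa_0(\tau),\mu_0(\tau)\lesssim\min(\tau,1/\tau)$.
\end{lemma}

The transport coefficients are
\begin{equation}\label{eq:coeffs}
\kappa=\mathfrak n(0)\int_0^\infty\kappa_0(\tau)\tau^{\alpha-1}\dd\tau,\qquad\mu=\mathfrak n(0)\int_0^\infty\mu_0(\tau)\tau^{\alpha-1}\dd\tau .
\end{equation}
Indeed, let $\xi\ne0$ be a frequency and substitute $s=\ve|\xi|\tau$. This gives
\begin{equation}\label{eq:symbol}
\frac1\delta\int_{s\le s_0}|\xi|\,\kappa_0\Big(\frac s{\ve|\xi|}\Big)\dd n=\kappa|\xi|^\zeta+O(\ve^\gamma|\xi|^2),
\end{equation}
and likewise for $\mu$. Here we used the H\"older continuity of $\mathfrak n$, and the fact that the range $s>s_0$ would contribute $O((\ve/s_0)^{1-\alpha}|\xi|^2)$.

\subsubsection{Proof of Lemma \ref{l:cell} for gas {\rm(A)}}

Let $\Omega=\frac{|w|^2-4}2$. It satisfies
\[
\la|w|\Omega\ra=0,\qquad\la|w|\Omega^2\ra=4\sqrt{2/\pi},\qquad\la w_1^2\Omega\ra=\tfrac12 .
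\]
By \eqref{eq:gap} and \eqref{eq:aniso},
\begin{equation}\label{eq:dual}
N_s^*(H)\lesssim s^{-1/2}\|H\|\ \text{ if }\la H\ra=0,\qquad N_s^*(H)\lesssim s^{1/2}\||w|^{-1/2}H\|\ \text{ if }H^{\rm rad}=0 .
\end{equation}
We claim that
\begin{equation}\label{eq:expand}
N_s^*\big(\cL_s\Omega-2sA_1|w|\Omega\big)\lesssim s^{\frac12}s^{\alpha-\frac23},\qquad N_s^*\Big(\cL_s(\Omega\hat w)-\frac{A_0}s\Omega w\Big)\lesssim s^{-\frac12}s^{\frac23}.
\end{equation}
For both we use $\cL_sH=\int k\,\E[|z|(H-H')\,|\,w]\,n(\mathrm ds_*)$.

We have $\Omega-\Omega'=\vt\,y\cdot(z-|z|\sigma)$. Averaging over $\sigma$ and integrating by parts in $w_*$,
\[
\E[|z|(\Omega-\Omega')\,|\,w]=\vt c_*\,\E[|z|(w\cdot z-4c)\,|\,w]=\vt c_*\big(2|w|\Omega+O(c_*(1+|w|)^3)\big).
\]
Furthermore
\[
k\vt c_*=\frac{s\,\Sigma}{s^2+s_*^2}=\frac{\pi s}{r_*}\Big(1+O\big(\min(1,s/s_*)^{2/3}\big)\Big),\qquad\int\min(1,s/s_*)^{2/3}\frac{n(\mathrm ds_*)}{r_*}\lesssim s^{\alpha-2/3}.
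\]
Hence $\cL_s\Omega-2sA_1|w|\Omega$ has norm $\lesssim s^{1+\alpha-2/3}$. It has mean zero, so \eqref{eq:dual} gives the first claim.

Now let $H=\Omega\hat w_i$. For $s_*<s$ this function is regular, so $d(H)\lesssim\vt^2$. By \eqref{eq:kernel}, these species contribute $O(s^{1/2})$ to the dual norm. For $s_*\ge s$ we use
\[
\big|w'-|w|\sigma\big|+\big||z|-|w|\big|\lesssim c_*(|w|+|w_*|),\qquad|\hat w'-\sigma|\le2\min\Big(1,\frac{|w'-|w|\sigma|}{|w|}\Big).
\]
Since $H(|w|\sigma)$ has mean zero in $\sigma$, it follows that $\E[|z|(H-H')\,|\,w]=|w|H+O(c_*(1+|w|)^3)$. The error is odd in $w$. For these species $sk=\pi r_*^2+O(s^{2/3})$ and $kc_*\lesssim1$. The second claim now follows from \eqref{eq:dual}. The same splitting shows that $D_s(H)\lesssim1/s$.

Define
\[
\Theta_s=\Big(1-\frac{\ve^2}{6A_0A_1s^2}\Delta\Big)^{-1}\theta,\qquad\phi_s=u\cdot p+\Omega\,\Theta_s-\frac\ve{A_0}\Omega\,\hat w\cdot\nabla\Theta_s .
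\]
In Fourier variables one sees that $|\Theta_s|\lesssim1$ and
\[
s|\Theta_s-\theta|+\ve|\nabla\Theta_s|+\frac{\ve^2}s|\nabla^2\Theta_s|\lesssim\min(s,\ve)=s^{1/2}\varpi_s .
\]
This gives the bounds on $\|\phi_s\|$ and $D_s(\phi_s-\chi_0)$. By \eqref{eq:expand}, up to an error of dual norm $\lesssim\ve^\gamma\varpi_s$, the terms of $e_s$ containing $\nabla\Theta_s$ cancel and $e_s$ equals
\[
\ve\,w\otimes w:\nabla u+|w|\Omega\Big(2sA_1(\Theta_s-\theta)-\frac{\ve^2}{sA_0}\hat w\otimes\hat w:\nabla^2\Theta_s\Big).
\]
The spherical mean of this function vanishes, by $\nabla\cdot u=0$ and the definition of $\Theta_s$. By \eqref{eq:dual}, its dual norm is $\lesssim\ve s^{1/2}\le\ve^{1/2}\varpi_s$. Finally,
\[
\la v\cdot\nabla_x\phi_s\ra=0,\qquad\la v\cdot\nabla_x\phi_s,p\ra=\tfrac12\nabla\Theta_s,\qquad\la v\cdot\nabla_x\phi_s,\psi\ra=-\frac{4\sqrt{2/\pi}}{3A_0}\,\frac\ve s\,\Delta\Theta_s .
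\]
So the lemma holds with $P_s=\Theta_s/2$, $\mu_0=0$ and
\[
\kappa_0(\tau)=\frac{4\sqrt{2/\pi}}{3A_0}\,\frac\tau{\tau^2+(6A_0A_1)^{-1}} .
\]
Since $\int_0^\infty\frac{\tau^\alpha}{1+\tau^2}\dd\tau=\frac\pi{2\cos(\pi\alpha/2)}$, formula \eqref{eq:coeffs} agrees with \eqref{eq:kappa}. \qed

\subsubsection{Proof of Lemma \ref{l:cell} for gas {\rm(B)}}

Here $\cL_s=s\cL_1$ and $D_1(f)\approx\|(1+|w|)^{1/2}(f-\la f\ra)\|^2$. We solve $e_s=0$ exactly, one Fourier mode at a time. Denote by $\phi$ and $\chi$ the Fourier coefficients of $\phi_s$ and $\chi_0$ at the frequency $\xi$. For $\xi=0$ take $\phi=\chi$. Otherwise choose coordinates in which $\xi=(|\xi|,0,0)$, and let $\tau=s/(\ve|\xi|)$. Since $\nabla\cdot u=0$, the function $\chi$ is a combination of $w_2$, $w_3$ and $\psi$. The equation is
\[
iw_1\phi+\tau\cL_1h=0,\qquad h=\phi-\chi .
\]
The form of $iw_1+\tau\cL_1$ is bounded on $L^2((1+|w|)M)$ and coercive up to a term of rank one. Its kernel is trivial, because an element of it is constant and then annihilated by $w_1$. By the Fredholm alternative there is a unique solution.

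Testing against $1$ gives $\la w_1\phi\ra=0$. Testing against $\phi$ and $h$ and taking real parts gives
\[
D_1(h)=-\operatorname{Re}\la\cL_1h,\chi\ra,\qquad\tau D_1(h)\le|\la w_1\chi,h\ra| .
\]
As $\la w_1\chi\ra=0$, we deduce that $D_1(h)^{1/2}\lesssim\min(1,1/\tau)|\chi|$. Testing against $w_1$ gives $|\la w_1^2\phi\ra|\lesssim\tau D_1(h)^{1/2}\lesssim|\chi|$. This controls the mean of $\phi$, so that $\|\phi\|\lesssim|\chi|$. We take $\la w_1^2\phi\ra$ as the Fourier coefficient of $P_s$.

By the reflections in $w_2$ and $w_3$, the form $(\chi,\tilde\chi)\mapsto\la iw_1\phi,\tilde\chi\ra$ is diagonal in the basis $w_2,w_3,\psi$. The entries for $w_2$ and $w_3$ coincide. All entries are real, because the equation is invariant under the reflection in $w_1$ combined with complex conjugation. Each entry therefore equals $\tau D_1(h)$. It is positive, since $D_1(h)=0$ would force $\phi=0$ with $h=-\chi$ constant. These entries define $\mu_0(\tau)$ and $\kappa_0(\tau)$. In particular $\mu,\kappa>0$. \qed

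\subsection{The ansatz}

Set
\[
a=a_0+b+\delta\one_{s>\ve}a_1,\qquad b=\one_{s\le s_0}(\phi_s-a_0),\qquad a_1=\tfrac12a_0^2+u_1\cdot p+P_*.
\]
Here $u_1=\nabla\Delta^{-1}\pa_t\theta$, which makes sense because $\pa_t\theta$ has mean zero. The function $P_*(t,x)$ is defined by
\begin{equation}\label{eq:pressure}
\int_{s>\ve}\Big(\frac m2|u|^2+\frac54\theta^2+P_*\Big)\dd n+\frac1\delta\int_{s\le s_0}P_s\dd n=P .
\end{equation}
Since $n((0,s_0])\approx\delta^{1/2}$, we have $|P_*|\lesssim\delta^{-1/2}$ and $\|b\|_n\lesssim\delta^{1/4}$. Also $N(b)^2\lesssim s_0^{1+\alpha}\le\delta$, and $D(b)\lesssim\int D_s(b)\dd n\lesssim\ve\delta$. Thus $N(b^\perp)\lesssim\delta$ by \eqref{eq:test}. As $P_*$ does not contribute to $a^\perp$, all the bounds \eqref{eq:a} follow.

Let $G=\pa_ta_0+v\cdot\nabla_xa_1$. Using $\la w_1^2(\psi-1)\ra=0$ and $\la(\psi-1)^2\ra=\la w_1^2(\psi-1)^2\ra=\frac52$, we compute
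\begin{equation}\label{eq:moments}
\begin{gathered}
\la G\ra=0,\qquad\la G,\psi\ra=\tfrac52(\pa_t\theta+u\cdot\nabla\theta),\\
\la G,p\ra=m(\pa_tu+u\cdot\nabla u)+\nabla\big(\tfrac m2|u|^2+\tfrac54\theta^2+P_*\big).
\end{gathered}
\end{equation}
In the same way, $v\cdot\nabla_xa_0$ is orthogonal to $1$, $p$ and $\psi$ for each $s$.

\subsection{The residual}

By \eqref{eq:quad}, $La_1=\Gamma(a_0,a_0)$. Therefore $-S=S_1+S_2+S_3$, where
\begin{align*}
S_1&=\pa_t(a-a_0)+\one_{s\le\ve}\pa_ta_0,\\
S_2&=-\ve^{-1}\big[L(\one_{s\le\ve}a_1)+B(a_0,a-a_0)+\Gamma(a-a_0,a-a_0)\big],\\
S_3&=\one_{s>\ve}G+\delta^{-1}\one_{s>s_0}v\cdot\nabla_xa_0+\delta^{-1}\one_{s\le s_0}v\cdot\nabla_x\phi_s+(\ve\delta)^{-1}Lb .
\end{align*}
We have $\|S_1\|_n\lesssim\delta^{1/4}$ and $\|s^{1/2}S_1\|_n\lesssim\delta^{1/2}$. Since $\la S_2\ra=\la S_3\ra=0$, this proves the second bound in \eqref{eq:S}. The bracket in $S_2$ is conservative, and by \eqref{eq:bil} its $N^*$ norm is $\lesssim\delta^{1/2}$. So \eqref{eq:test} gives $|\la S_2,U\ra_n|\lesssim(R\delta)^{1/2}[U]$.

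For $S_3$, decompose $U=\rho^U+\chi^\circ+U^\circ$. The term $\rho^U$ contributes nothing. By Lemma \ref{l:cell} and by \eqref{eq:symbol}, \eqref{eq:pressure} and \eqref{eq:moments}, the moments $\la S_3,p\ra_n$ and $\la S_3,\psi\ra_n$ equal the left-hand sides of the two evolution equations in \eqref{eq:fluid}, up to $O(\ve^\gamma)$. Hence $|\la S_3,\chi^\circ\ra_n|\lesssim\ve^\gamma[U]$.

It remains to test $S_3$ against $U^\circ$, for which $N(U^\circ)\lesssim(\ve\delta)^{1/2}[U]$. By \eqref{eq:gap} and \eqref{eq:mult}, the first two terms contribute at most a constant times
\[
\Big[\delta^{-1/2}\Big(\int_{s>\ve}\frac{\mathrm dn}s\Big)^{1/2}+\delta^{-1}\Big(\int_{s>s_0}\frac{\mathrm dn}s\Big)^{1/2}\Big]N(U^\circ)\lesssim\Big[\delta^{1/2}+\Big(\frac\ve{s_0}\Big)^{\frac{1-\alpha}2}\Big][U].
\]
The last two terms add up to $(\ve\delta)^{-1}(\one_{s\le s_0}e_s-\Gamma(b,1))$. Lemma \ref{l:cell} gives $N^*(\one_{s\le s_0}e_s)\lesssim\ve^\gamma(\ve\delta)^{1/2}$. By symmetry, \eqref{eq:bils} and \eqref{eq:K},
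\[
|\la\Gamma(b,1),U^\circ\ra_n|=|\la\Gamma(U^\circ,1),b\ra_n|\lesssim\int_{s\le s_0}\cK U^\circ(s)\,\varpi_s\dd n\lesssim s_0^{(\alpha-\beta)/2}\,\ve\delta\,[U].
\]
This proves the first bound in \eqref{eq:S} for $j=0$. The argument applies unchanged to the derivatives of $S$. \qed

\section{Local solutions (Proof of Proposition \ref{p:local})}\label{s:local}

We first solve the linear problem $\ve\delta\,\cT g+Lg=H$ with datum $g^{\rm in}$, and show that
\begin{equation}\label{eq:linear}
\|g\|_I^2\lesssim\mathfrak D:=\|g^{\rm in}\|_{\sharp,3}^2+\sup_\lambda\frac{\lambda^{-\alpha}}{\ve\delta}\int_IN^*(\one_{s\le\lambda}H)_3^2\dd t .
\end{equation}
In Proposition \ref{p:collision}(iii), restricting to $s>\frac12$ gives $|\chi^\circ|\lesssim\|f\|_n+N(f^\circ)$. Hence $N(f)^2\lesssim D(f)+\|f\|_n^2$. For each Fourier mode, replace $v$ by $\one_{s>\lambda}v$. The transport term is then a bounded skew form on $\cV$, by \eqref{eq:gap}. Lions' theorem provides a solution, with bounds independent of $\lambda$, and a weak limit as $\lambda\to0$ solves the problem. For each mode and almost every $s$ we have $\pa_tg_s\in L^2_t\cV_s'$. So the energy identity holds species by species, with no contribution from the transport. Summing these identities gives continuity in time and $E_1(g)\lesssim\mathfrak D$.

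Now sum them over $s\le\lambda$ only, for $\lambda$ dyadic, and write $(Lg)_s=\cL_sg-\Gamma_s(g,1)$. By \eqref{eq:bils} and \eqref{eq:K},
\[
E_\lambda(g)\lesssim\mathfrak D+\sum_{\lambda'\ge\lambda\text{ dyadic}}(\lambda')^{\alpha-\beta}E_{\lambda'}(g).
\]
For $\lambda'$ above a small constant we use $E_{\lambda'}\le(\lambda')^{-\alpha}E_1$. The other terms are absorbed after taking the maximum over finitely many scales. This proves \eqref{eq:linear}.

By \eqref{eq:bils} and \eqref{eq:K}, the source $H=\delta\Gamma(h,g)$ contributes $\lesssim\delta^2\|h\|_I^2\|g\|_I^2$ to $\mathfrak D$. The contraction principle gives existence, uniqueness and the bound on $\|g\|_I$.

For positivity, let $G=1+\delta g=G_+-G_-$, so that $\ve\delta\,\cT G=\Gamma(G,G)$. Taking positive or negative parts does not increase $d$. We may thus test the equation of species $s$ against $-G_-$. Since $\tri(G_+,G_+,G_-)\ge0$,
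\[
\frac{\ve\delta}2\frac{\mathrm d}{\mathrm dt}\|G_{-,s}\|^2\le\big\la-(LG_-)_s+\delta\Gamma_s(g,G_-)+\Gamma_s(G_-,G_+-1),\,G_{-,s}\big\ra .
\]
Here $G_+-1=\max(\delta g,-1)$. By Lemma \ref{l:coer}, $K(G_+-1)\lesssim\delta K(g)$ at every $x$, and also $\|G_+-1\|\le\delta\|g\|$. We can therefore repeat the proof of \eqref{eq:linear} for $G_-$, with index $0$ in place of $3$. It bounds the corresponding norm of $G_-$ by $C\delta\|g\|_I$ times itself. Hence $G_-=0$ if $\eta$ is small. \qed

\section{Convergence}\label{s:convergence}

\subsection{The modified unknowns}

Let
\[
\gamma_1=\tfrac14\min(2\alpha-1,\ 4\alpha-2-\beta),
\]
which is positive by Hypothesis \ref{hyp:gas}. Put $f=g-a$. We work on an interval $[0,t_1]\subset[0,T]$ on which the solution exists and satisfies
\begin{equation}\label{eq:boot}
\|f\|_{n,3}\le1,\qquad R^{1/2}\delta\,\|g\|_{\sharp,3}\le\ve^{\gamma_1}.
\end{equation}
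Constants will not depend on $t_1$ or $g$. With $h=\frac12(a+g)$, the difference $f$ solves
\begin{equation}\label{eq:f}
\cT f+\frac1{\ve\delta}Lf=\frac1\ve B(h,f)+S=\frac1\ve L(\ell^h\ell^f)+\frac1\ve C_1+S .
\end{equation}
The term $C_1$ is conservative. By \eqref{eq:bilperp}, \eqref{eq:a} and \eqref{eq:boot},
\begin{equation}\label{eq:C1}
R^{1/2}N^*(C_1)_3\lesssim\ve^\gamma\big(1+\delta^{-1}N(f^\perp)_3\big).
\end{equation}

Modulo invariants, $\ell^h\ell^f$ equals $\chi^h\chi^f+(\rho^f)^\flat\chi^g+(\rho^a)^\flat\chi^f$. For $|j|\le3$ and $f_j=\pa_x^jf$, it follows that
\[
\pa_x^jL(\ell^h\ell^f)=L\big(\chi^g\ell^{f_j}+q_j+\mathfrak r_j\big),
\]
where
\[
q_j=\pa_x^j\big(\chi^a\chi^f+\tfrac12(\chi^f)^2\big)-\chi^g\pa_x^j\chi^f,\qquad\mathfrak r_j=[\pa_x^j,\chi^g](\rho^f)^\flat+\pa_x^j\big((\rho^a)^\flat\chi^f\big).
\]
The function $q_j$ is a quadratic form in $(p,\psi)$ with coefficients independent of $s$. No factor $\chi^f$ in it carries three derivatives, so these coefficients are bounded in $H^1_x$ by $C\|f\|_{n,3}$. In the commutator, $(\rho^f)^\flat$ carries at most two derivatives. Also $\|s^{1/2}(\rho^a)^\flat\|_{n,3}\lesssim N(a-a_0)_3\lesssim\delta^{1/2}$. Therefore, by \eqref{eq:mult},
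\begin{equation}\label{eq:r}
R^{1/2}N(\mathfrak r_j)\lesssim Z(f)+\ve^\gamma .
\end{equation}

We now define
\[
\tilde\chi=\one_{s>\ve}\varphi_\ve\chi^g,\qquad\tilde q_j=\one_{s>\ve}q_j,\qquad V_j=f_j-\delta\tilde q_j,\qquad U_j=(1-\delta\tilde\chi)V_j,
\]
and
\[
\cE=\sum_{|j|\le3}\la U_j,V_j\ra_n+Z(f)^2,\qquad\cY^2=\cE+\frac1{\ve\delta}\sum_{|j|\le3}D(U_j).
\]
Since $\delta|\tilde\chi|\lesssim\delta\Lambda^2$ pointwise, we have $\cE\approx\|f\|_{n,3}^2+Z(f)^2$ and $[U_j]\lesssim\cY$. The definitions can be rewritten as
\begin{equation}\label{eq:star}
f_j=U_j+\delta\big(\chi^g\ell^{f_j}+q_j+\mathfrak z_j\big),\qquad\mathfrak z_j=\tilde\chi f_j^\perp+(\tilde\chi-\chi^g)\ell^{f_j}-\delta\tilde\chi\tilde q_j+\tilde q_j-q_j .
\end{equation}
By \eqref{eq:mult}, $N(\mathfrak z_j)\lesssim\Lambda^2N(f_j^\perp)+\ve^{1/2}\|f\|_{n,3}$. By \eqref{eq:test} and \eqref{eq:star},
\[
N(f_j^\perp)\lesssim\delta[U_j]+\delta\|f\|_{n,3}+\delta R^{1/2}N(\mathfrak z_j).
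\]
As $\delta R^{1/2}\Lambda^2\to0$, these two bounds give
\begin{equation}\label{eq:perp}
N(f^\perp)_3+N(V_j^\perp)\lesssim\delta\cY,\qquad N(g^\perp)_3\lesssim\delta(1+\cY),\qquad N(\mathfrak z_j)\lesssim\ve^{1/2}\cY .
\end{equation}

We also need the time derivative of $\chi^g$. Write \eqref{eq:g} as $\delta\pa_tg+v\cdot\nabla_xg=\ve^{-1}C_2$, with $C_2=-Lg^\perp+\delta\Gamma(g,g)$. By \eqref{eq:bil}, \eqref{eq:boot} and \eqref{eq:perp}, $R^{1/2}N^*(C_2)_2\lesssim\ve^\gamma(1+\cY)$. We test against $\one_{s>\ve}\chi$, where $\chi\in\cI$ and $|\chi|=1$. We have $D(\one_{s>\ve}\chi)=D(\one_{s\le\ve}\chi)\lesssim\ve\delta$, so that $[\one_{s>\ve}\chi]\lesssim1$. In the transport term we may replace $g$ by $g-a_0$, and then use \eqref{eq:flux}. Since $\delta\pa_t\chi^a=O(\delta)$, we obtain
\begin{equation}\label{eq:dt}
\|\delta\pa_t\chi^g\|_{H^2_x}+\|\delta\pa_t\chi^f\|_{H^2_x}\lesssim\cY+\ve^\gamma .
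\end{equation}

\subsection{The energy estimate}

We differentiate \eqref{eq:f} and insert \eqref{eq:star}. The large terms cancel, leaving
\[
\cT V_j+\frac1{\ve\delta}LU_j=\frac1\ve\big(\pa_x^jC_1+L\mathfrak r_j-L\mathfrak z_j\big)+\pa_x^jS-\delta\cT\tilde q_j=:H_j .
\]
Testing against $U_j$ gives
\begin{equation}\label{eq:identity}
\frac12\frac{\mathrm d}{\mathrm dt}\la U_j,V_j\ra_n+\frac1{\ve\delta}D(U_j)=\la H_j,U_j\ra_n-\frac12\big\la(\delta\cT\tilde\chi)V_j,V_j\big\ra_n .
\end{equation}
To justify this, mollify $V_j$ in $x$, which commutes with $\cT$, and work species by species. One can pass to the limit because $V_j\in L^2_{t,x}\cV$, $\cT V_j\in L^2_{t,x}\cV'$ and $\cT\tilde\chi\in L^2_tL^\infty$, and because $\tilde\chi$ is a bounded multiplier of $\cV$.

By \eqref{eq:test}, \eqref{eq:S}, \eqref{eq:C1}, \eqref{eq:r} and \eqref{eq:perp}, the conservative part of $H_j$ and the residual contribute
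\[
\lesssim\big(\ve^\gamma(1+\cY)+Z(f)\big)\cY .
\]
By \eqref{eq:dt}, the term $\delta\pa_t\tilde q_j$ contributes $\lesssim(\cY+\ve^\gamma)\cE^{1/2}$. By \eqref{eq:flux} and \eqref{eq:test}, the term $v\cdot\nabla_x\tilde q_j$ contributes $\lesssim\cE^{1/2}\cY$.

For the last term in \eqref{eq:identity}, split $V_j=\ell^{V_j}+V_j^\perp$ and put
\[
\mathfrak v=\|V_j\|_n+\Lambda^2\ve^{-1/2}N(V_j^\perp)\lesssim\cE^{1/2}+\ve^\gamma\cY .
\]
The part containing $v\cdot\nabla_x\tilde\chi$ is $\lesssim\mathfrak v^2$. For the product of two invariants this follows from the parity argument preceding \eqref{eq:flux}. For the other products it follows from \eqref{eq:gap} and \eqref{eq:mult}, since $s>\ve$. The part containing $\delta\pa_t\tilde\chi$ is $\lesssim\|\delta\pa_t\chi^g\|_{L^\infty_x}\|V_j\|_n\,\mathfrak v\lesssim(\cY+\ve^\gamma)\mathfrak v$, by \eqref{eq:boot} and \eqref{eq:dt}. Altogether, the right-hand side of \eqref{eq:identity} is
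\begin{equation}\label{eq:rhs}
\lesssim\ve^\gamma\cY^2+(\cE^{1/2}+\ve^\gamma)\cY .
\end{equation}

\subsection{The composition of the gas}

We show that $\frac{\mathrm d}{\mathrm dt}Z(f)^2$ obeys the same bound. The conservation of each species gives
\[
\pa_t\rho_s^f+\delta^{-1}\nabla\cdot\la vf_s\ra=\la S_s\ra .
\]
We compute the flux from \eqref{eq:star}, after decomposing $U_j$ as in Proposition \ref{p:collision}(iii). For $\chi,\chi'\in\cI$, the vectors $\la v\chi\ra$ and $\la v\chi\chi'\ra$ do not depend on $s$. With $u^g=\la v\chi^g\ra$, we find for $|j|\le3$
\[
\la vf_j\ra=\delta\,u^g\,\pa_x^j(\rho^f)^\flat+\mathfrak j_j+(\text{terms independent of }s),\qquad\mathfrak j_j=\la v(U_j^\circ+\delta\mathfrak z_j)\ra .
\]
By \eqref{eq:gap}, \eqref{eq:test} and \eqref{eq:perp},
\[
\|s^{1/2}\mathfrak j_j\|_n\lesssim N(U_j^\circ)+\delta N(\mathfrak z_j)\lesssim(\ve\delta)^{1/2}\cY=\delta R^{-1/2}\cY .
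\]
Let $|j|\le2$. By \eqref{eq:S}, the function $(\pa_t+u^g\cdot\nabla)\pa_x^j(\rho^f)^\flat$ is the sum of a term independent of $s$ and a term $\mathfrak h_j$ with $\|s^{1/2}\mathfrak h_j\|_n\lesssim R^{-1/2}\cY+\delta^{1/2}$. We multiply by $Rs\,\pa_x^j(\rho^f)^\flat$ and integrate. The first term drops out, because $\int s(\rho^f)^\flat\dd n=0$. Since $\nabla u^g$ is bounded,
\[
\frac{\mathrm d}{\mathrm dt}Z(f)^2\lesssim Z(f)^2+Z(f)(\cY+\ve^\gamma).
\]

We add this to \eqref{eq:identity} and use \eqref{eq:rhs} and Young's inequality. For small $\ve$ the result is $\frac{\mathrm d}{\mathrm dt}\cE+\cY^2\le C(\cE+\ve^{2\gamma})$. By \eqref{eq:a}, $\cE(0)^{1/2}\lesssim\mathfrak e+\ve^\gamma$. Gronwall's lemma gives
\begin{equation}\label{eq:main}
\sup_{[0,t_1]}\|f\|_{n,3}^2+\int_0^{t_1}\cY^2\dd t\lesssim(\mathfrak e+\ve^\gamma)^2 .
\end{equation}

\subsection{The smallest species}

It remains to improve the second bound in \eqref{eq:boot}. In this subsection all norms carry the index $3$. In the definition of $\|g\|_\sharp^2$, the scales $\lambda\ge\ve$ contribute at most $\delta^{-1}\|g\|_n^2\lesssim\delta^{-1}$. For the other scales consider
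\[
\mathfrak M=\sup_{\lambda\le\ve}\lambda^{-\alpha}\Big[\sup_{[0,t_1]}\|\one_{s\le\lambda}g\|_n^2+\frac1{\ve\delta}\int_0^{t_1}\!\!\int_{s\le\lambda}D_s(g)\dd n\dd t\Big],
\]
which is finite by the definition of a solution. Since $\Gamma(\rho^g,1)=0$ and $\Gamma_s(\chi^g,1)=\cL_s\chi^g$, equation \eqref{eq:g} reads
\[
\ve\delta\,\cT g_s+\cL_sg_s=(1+\delta\rho_s^g)\big(\cL_s\chi^g+\Gamma_s(g^\perp,1)\big)+\delta\,\Gamma_s(\ell^g+g^\perp,g-\rho^g).
\]
By \eqref{eq:gap}, \eqref{eq:mult} and \eqref{eq:bils}, the $N_s^*$ norm of the right-hand side is
\[
\lesssim(1+\delta\|g_s\|)\big(s^{1/2}+\cK g^\perp(s)\big)+\delta\|g\|_\sharp D_s(g)^{1/2}.
\]
The factor $\delta\|g\|_\sharp$ is small by \eqref{eq:boot}. The energy identity for the species $s\le\lambda$ and \eqref{eq:K} thus give
\[
\mathfrak M\lesssim\|g^{\rm in}\|_\sharp^2+\frac1{\ve\delta}\int_0^{t_1}\Big(\ve+\int s^{-\beta}N_s(g^\perp)^2\dd n\Big)\dd t .
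\]
For $s\le\ve$ we use $N_s(g^\perp)^2\lesssim D_s(g)+s$ and a dyadic sum. For $s>\ve$ we use $\int_0^{t_1}N(g^\perp)^2\dd t\lesssim\delta^2$, which follows from \eqref{eq:perp} and \eqref{eq:main}. We obtain
\[
\mathfrak M\lesssim\delta^{-1}+\ve^{\alpha-\beta}\mathfrak M+R\ve^{-\beta}.
\]
The middle term is absorbed. Therefore, on $[0,t_1]$,
\begin{equation}\label{eq:sharp}
R\delta^2\|g\|_{\sharp,3}^2\lesssim\ve^{2\alpha-1}+\ve^{4\alpha-2-\beta}\lesssim\ve^{4\gamma_1}.
\end{equation}

\subsection{End of the proof of Theorem \ref{t:main}}

Choose $\mathfrak e_0$ and $\ve_0$ so small that \eqref{eq:main} implies $\|f\|_{n,3}\le\frac12$. This bound and \eqref{eq:sharp} hold at $t=0$, by the assumptions on the datum. Suppose that a non-negative solution exists and satisfies both bounds up to a time $t<T$. By \eqref{eq:sharp}, $\delta\|g(t)\|_{\sharp,3}\le\eta$. Proposition \ref{p:local} extends the solution up to $\min(t+\ve\delta,T)$, and on the new interval $R^{1/2}\delta\|g\|_{\sharp,3}\le C\ve^{2\gamma_1}\le\ve^{\gamma_1}$. The norm $\|f\|_{n,3}$ is continuous in time, and by \eqref{eq:main} it cannot reach $1$. So \eqref{eq:boot} holds on the longer interval, and then so do \eqref{eq:main} and \eqref{eq:sharp}, with the same constants.

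After finitely many steps we reach $T$. Finally, \eqref{eq:main} and \eqref{eq:a} give
\[
\sup_{[0,T]}\|g-a_0\|_{n,3}\le\sup_{[0,T]}\big(\|f\|_{n,3}+\|a-a_0\|_{n,3}\big)\lesssim\mathfrak e+\ve^\gamma ,
\]
which proves the theorem. \qed

\end{document}
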